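\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\dist}{dist}

\title[Fourier series on $\SL_3(\Z)$]{Fourier series on $\SL_3(\Z)$ diverge in every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p\neq 2$, the elements of $\SL_3(\Z)$ cannot be ordered so as to form a Schauder basis of its non-commutative $L_p$ space. More precisely, the partial sum operator over any finite set containing the ball of radius $R$ has norm at least a positive power of $R$.

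The proof starts from de la Salle's use of Besicovitch sets to bound the Littlewood-Paley pieces of a symbol. That bound is not summable over scales. We show that for symbols with values in $\{0,1\}$, a bound of the same kind holds across many scales at once, and we conclude by a discrete form of rank $0$ reduction.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group and $\LL\Gamma$ its von Neumann algebra. An element $x$ of the non-commutative $L_p$ space $L_p(\LL\Gamma)$ is determined by its Fourier series $\sum_g \widehat x(g)\lambda(g)$. For $F\subset\Gamma$, let $P_F$ be the Fourier multiplier that keeps the terms with $g\in F$, and let $\|P_F\|_p\in[0,\infty]$ be its norm on $L_p(\LL\Gamma)$. When $F$ is finite, $P_Fx$ is a partial sum. The basic convergence problem is the following.

\begin{que}\label{que:main} Let $1<p<\infty$, $p\neq2$. Is there an exhaustion of $\Gamma$ by finite sets $F_n$ such that $P_{F_n}x\to x$ for all $x\in L_p(\LL\Gamma)$? Can the unitaries $\lambda(g)$ even be ordered into a Schauder basis?
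\end{que}

For $\Z$ the answer is yes, by the theorem of M.~Riesz. For $\Z^2$ it is still yes, but the order matters: squares work and, by Fefferman's theorem \cite{Fef}, discs do not. Trigonometric bases also exist on quantum tori \cite{OST}. On free groups, word balls fail for $p>3$ \cite{BF}. On hyperbolic groups, Mei and Vargas-Loaiza \cite{MV} obtain convergence for $p\geq2$ along an exhaustion that depends on $x$. For residually finite groups with the approximation property, Junge and Ruan \cite{JR} show that $L_p(\LL\Gamma)$ has a basis, but their basis is not made of group elements.

The natural candidates for a negative answer are higher rank lattices. Lafforgue and de la Salle \cite{LdlS} proved that no summation method works for Fourier series with \emph{operator} coefficients on $\SL_3(\Z)$ when $|\frac1p-\frac12|>\frac14$. For $\SL_{2d-1}(\Z)$ the condition becomes $|\frac1p-\frac12|>\frac1{2d}$ \cite{dLdlS1}. These proofs go through Schur multipliers, and Lai and Liu \cite{LL} recently showed that this obstruction disappears on $\SL_3(\Z)$ for $\frac43\leq p\leq4$: there are finitely supported symbols tending to $1$ whose Schur multipliers are uniformly completely bounded on the Schatten class $S_p$. As far as we can tell, the literature leaves Question~\ref{que:main} open for $\SL_3(\Z)$ at every $p\neq2$, and for $\frac43\leq p\leq4$ even with operator coefficients.

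Our main result answers it for all $p\neq 2$, with scalar coefficients. Fix a finite generating set of $\SL_3(\Z)$, and put
\[ \alpha=\frac1{15}\min\Big(\Big|\frac1p-\frac12\Big|,\frac14\Big).\]

\begin{thm}\label{thm:main} Let $1<p<\infty$, $p\neq2$. There is $c>0$ such that every finite set $F\subset\SL_3(\Z)$ containing the ball of radius $R$ satisfies
\[ \|P_F\|_p\geq cR^{\alpha}.\]
\end{thm}

\begin{cor}\label{cor:basis} Let $1<p<\infty$, $p\neq2$, and let $\Lambda$ be a countable group containing a finite index subgroup of $\SL_3(\Z)$, for example $\SL_n(\Z)$ with $n\geq3$. For every exhaustion of $\Lambda$ by finite sets $F_n$, there is $x\in L_p(\LL\Lambda)$ with $\sup_n\|P_{F_n}x\|_p=\infty$. In particular, no ordering of $(\lambda(g))_{g\in\Lambda}$ is a Schauder basis of $L_p(\LL\Lambda)$.
\end{cor}

Nothing is assumed on the shape of $F$. This is the main difference with Fefferman's theorem and with its extension to Lie groups \cite{PST}, which concern sets with a smooth boundary. Theorem~\ref{thm:main} also holds for completely bounded Schur multipliers (Remark~\ref{rem:schur}), so the symbols of Lai and Liu cannot be replaced by indicator functions for any $p\neq2$. We do not treat cocompact lattices, and we have not optimized $\alpha$. The theorem rests on two statements that we present next.

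\subsection{Rank $0$ reduction for idempotents}

Lafforgue's method \cite{Laf}, called rank $0$ reduction in \cite{dlS}, turns local regularity estimates for a function on a higher rank group into convergence at infinity. We use the variant due to Oppenheim \cite{Opp}, developed further by de Laat and de la Salle \cite{dLdlS2}, in which Heisenberg subgroups take the place of compact subgroups. Index the elementary subgroups of $\SL_3(\Z)$ by $\Z/6\Z$:
\begin{align*}
U_0(t)&=1+te_{12},& U_1(t)&=1+te_{13},& U_2(t)&=1+te_{23},\\
U_3(t)&=1+te_{21},& U_4(t)&=1+te_{31},& U_5(t)&=1+te_{32}.
\end{align*}
Let $\mu_i^n$ be the uniform probability measure on $\{U_i(t)\mid 0\leq t<2^n\}$. Products of measures denote convolutions. Set
\[ \nu_k=\mu_0^{2k}\mu_1^{6k}\mu_2^{2k}\mu_3^{2k}\mu_4^{6k}\mu_5^{2k}.\]
We show that every set defining a bounded multiplier has a density along these measures.

\begin{thm}\label{thm:density} Let $1<p<\infty$, $p\neq2$. There is $C$ such that for every $F\subset\SL_3(\Z)$ with $\|P_F\|_p<\infty$, the limit $\nu_\infty(F)=\lim_k\nu_k(F)$ exists and
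\[ |\nu_k(F)-\nu_\infty(F)|\leq C\|P_F\|_p\,k^{-\alpha}\qquad(k\geq1).\]
\end{thm}

\subsection{Regularity of idempotent symbols}

The local estimate comes from the main idea of \cite{dlS}. De la Salle observed there that Fefferman's argument applies to an arbitrary radial symbol and measures its regularity: in the plane, a Besicovitch set bounds the $n$-th Littlewood-Paley piece of the symbol by $n^{-|\frac1p-\frac12|}$ \cite[Theorem 1.9]{dlS}. He also showed that rank $0$ reduction needs only a very weak modulus of continuity \cite[Theorem 1.4]{dlS}. The two facts do not combine in the plane, because the first bound is not summable in $n$. By \cite{LL}, this cannot be repaired for general symbols.

For indicator functions it can. In the next theorem the exponent $y$ is moved across a number of scales comparable to $N$, at a total cost that is still a negative power of $N$.

\begin{thm}\label{thm:regularity} Let $1<p<\infty$, $p\neq2$. There is $C$ such that the following holds. Let $i,j,k,l$ be consecutive elements of $\Z/6\Z$, in increasing or decreasing order. Let $N\geq1$ and $x,y,y',z,w\in[N,10N]$ be integers with
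\[ \max(y,y')\leq x+z-N,\qquad z\leq\min(y,y')+w.\]
Then for every $F\subset\SL_3(\Z)$,
\[ \big|\mu_i^x\mu_j^y\mu_k^z\mu_l^w(F)-\mu_i^x\mu_j^{y'}\mu_k^z\mu_l^w(F)\big|\leq C\|P_F\|_p\,N^{-\alpha}.\]
The same is true if both products are written in the reverse order.
\end{thm}

The proof goes as follows. De la Salle's argument, carried out on the Heisenberg group, shows that the density of $F$ changes little from one scale to the next, and that this remains true on every congruence class of moderate modulus. On the other hand, at any given scale $F$ is close to a union of such classes. So if the density changes slightly between two distant scales, there is a class on which it changes from about $0$ to about $1$. We halve the range of scales, pass to a smaller class and repeat. After $O(\log N)$ steps we reach a jump between two neighbouring scales, which is impossible. This last argument is a density increment in the spirit of Roth's theorem. An earlier instance of the rigidity of idempotent $L_p$ multipliers is the theorem of Lebedev and Olevskii \cite{LO} that on $\R^n$ they agree almost everywhere with indicators of open sets.

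\subsection*{Organization} Section~\ref{sec:prelim} derives square function estimates from the boundedness of a multiplier and recalls the Besicovitch construction. Section~\ref{sec:reduction} deduces all the other results from Theorem~\ref{thm:regularity}. Section~\ref{sec:regularity} reduces that theorem to three lemmas of commutative harmonic analysis. The first is proved in Section~\ref{sec:besicovitch} and the other two in Section~\ref{sec:arithmetic}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier multipliers}\label{subsec:multipliers}

From now on $\Gamma=\SL_3(\Z)$. We refer to \cite{PX} for non-commutative $L_p$ spaces. The norm $\|P_F\|_p$ is unchanged if $F$ is replaced by a translate $gFh$ or by its transpose $F^T$, because multiplication by unitaries and trace preserving anti-automorphisms are isometric on $L_p$. It is at least $1$ if $F\neq\emptyset$. Since $P_F$ is an orthogonal projection on $L_2$, duality gives $\|P_F\|_p=\|P_F\|_{p'}$, and interpolation gives $\|P_F\|_4\leq\|P_F\|_p$ for $p\geq4$. We may therefore assume that $2<p\leq4$. We write
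\[ r=\frac p{p-1},\qquad \kappa=\frac12-\frac1p=\frac1r-\frac12,\qquad\text{so that }\alpha=\frac\kappa{15}.\]

The letter $C$ and the notation $O(\cdot)$ refer to constants depending only on $p$ and on auxiliary functions that are fixed once and for all. We put $[A]=\{0,\dots,A-1\}$, $\T=\R/\Z$ and $e(t)=e^{2i\pi t}$, and $\|\eta\|$ is the distance from $\eta\in\T$ to $0$. An \emph{interval} is a set of consecutive integers, and a \emph{box} is a product of two intervals. The Fourier transform on $\R$ is $\widehat u(t)=\int u(x)e(tx)\,dx$.

\subsection{Square function estimates}\label{subsec:square}

Let $f:\Z^3\to[0,1]$. For $a\in\Z$, let $T_a$ be the Fourier multiplier on $\T^2$ that multiplies $e(s\eta+b\xi)$ by $f(a,s,b)$. Let $\sigma_a$ be the measure preserving shear
\[ \sigma_ag(\eta,\xi)=g(\eta,\xi+a\eta).\]
For $K\geq1$, we say that $f$ is \emph{$K$-admissible} if, for one choice of the sign $\pm$ and for all finite families $(g_a)$ in $L_p(\T^2)$,
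\begin{align}
\Big\|\big(\sum_a|T_ag_a|^2\big)^{\frac12}\Big\|_p&\leq K\Big\|\big(\sum_a|g_a|^2\big)^{\frac12}\Big\|_p,\label{eq:A1}\\
\Big\|\big(\sum_a|\sigma_{\pm a}T_ag_a|^2\big)^{\frac12}\Big\|_p&\leq K\Big\|\big(\sum_a|\sigma_{\pm a}g_a|^2\big)^{\frac12}\Big\|_p.\label{eq:A2}
\end{align}
Both $T_a$ and $\sigma_{\pm a}T_a\sigma_{\pm a}^{-1}$ are Fourier multipliers with real symbols. By duality, \eqref{eq:A1} and \eqref{eq:A2} also hold with $r$ in place of $p$.

Two operations preserve $K$-admissibility.
\begin{enumerate}
\item[(i)] Replacing $f$ by $f(a_0+a,s,b)$ or by $f(a_0-a,s,b)$. Indeed, a shear that is common to all the terms does not change the norms. The second substitution reverses the sign, so in the proofs we always take the sign $+$.
\item[(ii)] Replacing $f$ by $f(a,s_a+qs,b_a+qb)$, where $q\geq1$ and the integers $s_a,b_a$ may depend on $a$. To see this, test the inequalities on the functions $e(s_a\eta+b_a\xi)g_a(q\eta,q\xi)$. The dilation by $q$ preserves the measure and commutes with the shears.
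\end{enumerate}

The next lemma plays the role of Meyer's lemma in \cite{Fef}. It does not require complete boundedness.

\begin{lem}\label{lem:meyer} Let $i,j,k$ be consecutive in $\Z/6\Z$, in either order, let $F\subset\Gamma$ be nonempty with $\|P_F\|_p<\infty$, and let $\gamma,\gamma'\in\Gamma$. Then
\[ f(a,s,b)=1_F\big(\gamma U_i(a)U_j(s)U_k(b)\gamma'\big)\]
is $C\|P_F\|_p$-admissible.
\end{lem}

\begin{proof}
After translating $F$ we can take $\gamma=\gamma'=1$. The group $U_j$ commutes with $U_i$ and $U_k$, and
\begin{equation}\label{eq:commutation} U_i(a)U_k(b)=U_j(\pm ab)U_k(b)U_i(a).\end{equation}
We treat the sign $+$, the other being identical. Identify the von Neumann algebra generated by $U_j$ and $U_k$ with $L_\infty(\T^2)$, by sending $\lambda(U_j(s)U_k(b))$ to $e(s\eta+b\xi)$. Given trigonometric polynomials $g_a$, put $x_a=\lambda(U_i(a))g_a$. Then
\[ x_a^*x_a=|g_a|^2,\qquad x_ax_a^*=|\sigma_ag_a|^2,\qquad P_Fx_a=\lambda(U_i(a))T_ag_a.\]
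Write $\mathrm{col}(g)=\|(\sum|g_a|^2)^{1/2}\|_p$ and $\mathrm{row}(g)=\|(\sum|\sigma_ag_a|^2)^{1/2}\|_p$. The non-commutative Khintchine inequality \cite{LP,PX} says that for independent random signs $\epsilon_a$, the quantity $(\E\|\sum\epsilon_ax_a\|_p^2)^{1/2}$ lies between $\max(\mathrm{col}(g),\mathrm{row}(g))$ and $C$ times this maximum. Hence, with $Tg=(T_ag_a)_a$,
\begin{equation}\label{eq:max} \max(\mathrm{col}(Tg),\mathrm{row}(Tg))\leq C\|P_F\|_p\max(\mathrm{col}(g),\mathrm{row}(g)).\end{equation}

We separate the two norms by a random translation. For $t\in\T$ put $g^t_a(\eta,\xi)=g_a(\eta-t,\xi)$. This changes neither $\mathrm{col}(g)$ nor $\mathrm{col}(Tg)$, and
\[ \int_\T\mathrm{row}(g^t)^p\,dt=\int_\T\iint_{\T^2}\Big(\sum_a|g_a(\eta',\xi+a\eta)|^2\Big)^{\frac p2}d\eta\,d\xi\,d\eta'.\]
Fix $\eta'$. The functions $W_a=|g_a(\eta',\xi+a\eta)|^2$ of $(\eta,\xi)\in\T^2$ are pairwise independent. Since $\theta=\frac p2-1$ lies in $(0,1]$, subadditivity of the $\theta$-th power and Jensen's inequality, applied conditionally on $W_a$, give
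\begin{align*}
\E\Big(\sum_aW_a\Big)^{1+\theta}&\leq\sum_a\E W_a^{1+\theta}+\sum_a\E\Big[W_a\Big(\sum_{a'\neq a}W_{a'}\Big)^\theta\Big]\\
&\leq\sum_a\E W_a^{1+\theta}+\Big(\sum_a\E W_a\Big)^{1+\theta}.
\end{align*}
Each of the last two terms is at most $\int(\sum_a|g_a(\eta',\xi)|^2)^{p/2}d\xi$. So there is $t$ with $\mathrm{row}(g^t)\leq2\,\mathrm{col}(g)$, and \eqref{eq:max} applied to $g^t$ proves \eqref{eq:A1}. The same argument for the functions $\sigma_ag_a$, the multipliers $\sigma_aT_a\sigma_a^{-1}$ and the shears $\sigma_{-a}$ proves \eqref{eq:A2}.
\end{proof}

\subsection{The Besicovitch construction}

We use the classical dyadic arrangement of lines, see Keich \cite{Kei}. Let $L\geq2$. For $j=\sum_{k<L}\epsilon_k2^k\in[2^L]$ with $\epsilon_k\in\{0,1\}$, put
\[ y_j=\sum_{k<L}\epsilon_k2^k\frac kL,\qquad \ell_j(t)=jt+y_j=\sum_{k<L}\epsilon_k2^k\Big(t+\frac kL\Big).\]

\begin{lem}\label{lem:lines} For $t>0$, the points $\ell_j(t)$ are $t$-separated. For $-1\leq t\leq-\frac12$, the union of the segments $[\ell_j(t)-4,\ell_j(t)+4]$ has measure at most $C2^L/L$.
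\end{lem}

\begin{proof}
Let $t>0$, and let $k$ be the highest digit where $j$ and $j'$ differ. Then
\[|\ell_j(t)-\ell_{j'}(t)|\geq\Big(t+\frac kL\Big)\Big(2^k-\sum_{i<k}2^i\Big)\geq t.\]
For $-1\leq t\leq-\frac12$, let $k_0=\lfloor-tL\rfloor$, so that $\frac L2-1\leq k_0\leq L$. The digits $k<k_0$ contribute at most $\sum_{k<k_0}2^k(k_0-k+1)/L\leq3\cdot2^{k_0}/L$ in absolute value, and there are $2^{L-k_0}$ choices for the other digits. The measure is therefore at most $2^{L-k_0}(6\cdot2^{k_0}/L+8)\leq C2^L/L$.
\end{proof}

\section{From regularity of symbols to divergence of Fourier series}\label{sec:reduction}

In this section we assume Theorem~\ref{thm:regularity}. The moves in the next proof follow \cite{Opp,dLdlS2}. We choose a path along which the additional condition $z\leq\min(y,y')+w$ always holds.

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Assume that $F\neq\emptyset$ and consider the measures
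\[ \nu(x,y,z)=\mu_0^x\mu_1^y\mu_2^z\mu_3^z\mu_4^y\mu_5^x,\qquad\widetilde\nu(x,y,z)=\mu_2^z\mu_1^y\mu_0^x\mu_5^x\mu_4^y\mu_3^z,\]
with all the exponents in $[N,10N]$. We write $\nu\approx\nu'$ if $|\nu(F)-\nu'(F)|\leq C\|P_F\|_pN^{-\alpha}$. Theorem~\ref{thm:regularity} holds uniformly for all the translates of $F$, so it applies to any four consecutive factors of these products. This gives the first three of the following rules.
\begin{enumerate}
\item If $z,z'\leq y$, then $\nu(x,y,z)\approx\nu(x,y,z')$. Use the factors $\mu_1\mu_2\mu_3\mu_4$ to change the exponent of $\mu_2$, and the same factors read from right to left to change that of $\mu_3$.
\item If $x,x'\leq y$, then $\widetilde\nu(x,y,z)\approx\widetilde\nu(x',y,z)$. Use $\mu_1\mu_0\mu_5\mu_4$ in the same way.
\item If $y,y'\leq x+z-N$, then $\nu(x,y,z)\approx\nu(x,y',z)$. Use $\mu_0\mu_1\mu_2\mu_3$, and then $\mu_2\mu_3\mu_4\mu_5$ read from right to left.
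\item If $y\geq x+z+N$, then $\nu(x,y,z)\approx\widetilde\nu(x,y,z)$.
\end{enumerate}
For the last rule, \eqref{eq:commutation} shows that reversing $\mu_0^x\mu_1^y\mu_2^z$ translates the middle variable by less than $2^{x+z}$. This changes the measure of any set by at most $2^{x+z-y}\leq 2^{-N}$. The same applies to $\mu_3^z\mu_4^y\mu_5^x$.

Now let $k\leq k'\leq\frac76k$ and $N=k$. The rules (1), (3), (1), (4), (2), (4) give in turn
\begin{multline*}
\nu_k=\nu(2k,6k,2k)\approx\nu(2k,6k,6k)\approx\nu(2k,6k',6k)\approx\nu(2k,6k',2k')\\
\approx\widetilde\nu(2k,6k',2k')\approx\widetilde\nu(2k',6k',2k')\approx\nu(2k',6k',2k')=\nu_{k'}.
\end{multline*}
Summing along a sequence $k_{n+1}=\lfloor\frac76k_n\rfloor$, we get $|\nu_k(F)-\nu_{k'}(F)|\leq C\|P_F\|_pk^{-\alpha}$ for all $k'\geq k\geq12$. The values $k<12$ are absorbed in the constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
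The atoms of $\nu_k$ have mass at most $2^{-2k}$, so $\nu_\infty(F)=0$ when $F$ is finite. The word length of $U_i(t)$ is $O(\log(2+|t|))$ \cite{LMR}, so $\nu_k$ is supported in the ball of radius $C_0k$ for some $C_0$. If $R\geq C_0$ and $k=\lfloor R/C_0\rfloor$, then $\nu_k(F)=1$, and Theorem~\ref{thm:density} gives $1\leq C\|P_F\|_pk^{-\alpha}$. For $R<C_0$ we use $\|P_F\|_p\geq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:basis}]
Let $\Gamma_0\subset\Lambda$ have finite index in $\Gamma$, and let $\gamma_1,\dots,\gamma_m$ represent $\Gamma/\Gamma_0$. The space $L_p(\LL\Gamma_0)$ is a contractively complemented subspace of both $L_p(\LL\Lambda)$ and $L_p(\LL\Gamma)$. Hence the finite sets $F_n'=\bigcup_i\gamma_i(F_n\cap\Gamma_0)$, which exhaust $\Gamma$, satisfy $\|P_{F'_n}\|_p\leq m\|P_{F_n}\|_p$. By Theorem~\ref{thm:main} these norms tend to infinity, and the uniform boundedness principle provides $x$. If the $\lambda(g)$ formed a Schauder basis, its partial sum projections would be of the form $P_{F_n}$.
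\end{proof}

\begin{rem}\label{rem:schur}
The boundedness of $P_F$ is used only in Lemma~\ref{lem:meyer}, and only for the restrictions of translates of $F$ and $F^T$ to the six Heisenberg subgroups $\langle U_{j-1},U_{j+1}\rangle$. On these amenable groups, Fourier and Herz-Schur multipliers have the same completely bounded norm \cite{NR}. So Theorems~\ref{thm:main}, \ref{thm:density} and \ref{thm:regularity} remain true if $\|P_F\|_p$ is replaced by the completely bounded norm on $S_p(\ell_2\Gamma)$ of the Schur multiplier with symbol $1_F(gh^{-1})$.
\end{rem}

\section{Regularity of idempotent symbols}\label{sec:regularity}

For the rest of the paper, $N$ is an integer that is sufficiently large in terms of $p$, and
\[ 1\leq K\leq N^\alpha,\qquad\varepsilon=N^{-\alpha},\qquad\delta=e^{-(\log N)^3},\qquad Q=2^{N^{1/4}}.\]
Let $M$ be the least power of $2$ above $e^{(\log N)^4}$. Thus $M$ exceeds any fixed power of $1/\delta$, and $Q$ exceeds any fixed power of $M$.

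A \emph{class of modulus $q$} is a coset $\cC$ of $q\Z^2$ in $\Z^2$. For a box $\cB$ and a function $u$ on $\Z^2$ we put
\[ \langle u\rangle_{\cC,\cB}=\frac{q^2}{|\cB|}\sum_{\cC\cap\cB}u.\]
With this normalization, $\langle u\rangle_{\cC,\cB}$ is exactly the mean of $\langle u\rangle_{\cC',\cB}$ over the subclasses $\cC'\subset\cC$ of any given modulus $qq'$. If $q\leq Q$ and the sides of $\cB$ are at least $2^{N/2}$, it equals the usual mean of $u$ on $\cC\cap\cB$ up to a factor $1+O(2^{-N/3})$.

Let $\cR\subset\T$ be the set of rationals with denominator at most $M$, and let $\cV$ be the linear span of the functions $s\mapsto e(\omega s)$, $\omega\in\cR$. We write $\dist_X$ for the distance in $L_2$ of the uniform probability measure on a finite set $X$.

Theorem~\ref{thm:regularity} follows from three lemmas. The first is the Besicovitch estimate. It compares nearby scales.

\begin{lem}\label{lem:flat} Let $f$ be $K$-admissible, and let $A,S,B$ be powers of $2$ such that $\min(A,S,B,AB/S)\geq2^N$. For all $a\in[A]$ outside a set of proportion at most $2^{-N^{1/3}}$, we have
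\[ \big|\langle f(a,\cdot,\cdot)\rangle_{\cC,I\times J}-\langle f(a,\cdot,\cdot)\rangle_{\cC,I'\times J}\big|<\varepsilon\]
for all classes $\cC$ of modulus at most $Q$, all intervals $J$ of length at least $B/M$, and all intervals $I,I'\subset[2S]$ of length at least $S/M$.
\end{lem}

The second says that only rational frequencies occur in the central variable.

\begin{lem}\label{lem:rational} Let $f$ be $K$-admissible, and let $A,S,B\geq2^N$ be powers of $2$ with $S\leq AB$. Cut $[S]$ into $M$ intervals $I$ of equal length. The mean of $\dist_I(f(a,\cdot,b),\cV)^2$ over $a\in[A]$, $b\in[B]$ and $I$ is at most $\delta^2$.
\end{lem}

The third is the only place where we use that the symbol is idempotent.

\begin{lem}\label{lem:zeroone} Let $\phi:\Z^2\to\{0,1\}$ be the symbol of a Fourier multiplier of norm at most $K$ on $L_r(\T^2)$. Let $\cB_0,\dots,\cB_\ell$, with $\ell\leq10N$, be boxes whose sides are at least $2^{N/2}$. Assume that
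\begin{enumerate}
\item[(a)] $\dist_{\cB_n}(\phi,\cV\otimes\cV)^2\leq\delta$ for every $n$;
\item[(b)] $|\langle\phi\rangle_{\cC,\cB_n}-\langle\phi\rangle_{\cC,\cB_{n+1}}|<\varepsilon$ for every $n<\ell$ and every class $\cC$ of modulus at most $Q$.
\end{enumerate}
Then the means of $\phi$ on $\cB_0$ and on $\cB_\ell$ differ by less than $\varepsilon$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:regularity} assuming the three lemmas]
Transposition reverses products and sends $U_i(t)$ to $U_{i+3}(t)$, so the statement for the reversed products follows from the other one. Assume that $y\leq y'$ and $F\neq\emptyset$, and put
\[ f(a,s,b,d)=1_F\big(U_i(a)U_j(s)U_k(b)U_l(d)\big).\]
By Lemma~\ref{lem:meyer}, with $K=C\|P_F\|_p$, the function $f$ is $K$-admissible in $(a,s,b)$ for each $d$, and $K$-admissible in $(s,b,d)$ for each $a$. If $N$ is bounded or $K>N^\alpha$ there is nothing to prove, so the three lemmas are available.

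Cut $[2^z]$ into $M$ equal intervals $J$. For $y\leq n\leq y'$, cut $[2^n]$ into $M$ equal intervals $I$. We apply Lemma~\ref{lem:rational} to the variables $(a,s,b)$, using $n\leq x+z$, and to the variables $(s,b,d)$, using $z\leq n+w$. The orthogonal projections onto $\cV$ in the variable $s$ and in the variable $b$ commute on $L_2(I\times J)$. Therefore
\[ \dist_{I\times J}\big(f(a,\cdot,\cdot,d),\cV\otimes\cV\big)^2\]
has mean at most $2\delta^2$ over $a\in[2^x]$, $d\in[2^w]$, $I$ and $J$.

Call a triple $(a,d,J)$ \emph{good} if for every $n\in[y,y']$ the following two conditions hold:
\begin{itemize}
\item the squared distance above is at most $\delta$ for at least one of the intervals $I\subset[2^n]$, which we denote by $I_n$;
\item the conclusion of Lemma~\ref{lem:flat} holds at $a$, for the function $f(\cdot,\cdot,\cdot,d)$ and $(A,S,B)=(2^x,2^n,2^z)$.
\end{itemize}
Lemma~\ref{lem:flat} applies because $x+z-n\geq N$. By Markov's inequality, the proportion of triples that are not good is at most $20N\delta+10N2^{-N^{1/3}}\leq\varepsilon$.

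Fix a good triple and let $\phi=f(a,\cdot,\cdot,d)$. By \eqref{eq:A1} it is a multiplier of norm at most $K$ on $L_r(\T^2)$. The boxes $I_n\times J$ satisfy (a) and (b) of Lemma~\ref{lem:zeroone}, so the means of $\phi$ on $I_y\times J$ and on $I_{y'}\times J$ differ by less than $\varepsilon$. By Lemma~\ref{lem:flat} with modulus $1$, we can replace $I_y$ by $[2^y]$ and $I_{y'}$ by $[2^{y'}]$ at a cost of $\varepsilon$ each. Averaging over all triples, the difference in the theorem is at most $4\varepsilon$.
\end{proof}

\section{Quantitative regularity from Besicovitch sets}\label{sec:besicovitch}

We deduce Lemma~\ref{lem:flat} from a bound on a single Littlewood-Paley piece. It is a discrete version of \cite[Lemma 5.1]{dlS}. The new point is that we need a bound for almost every slope $a$, with a very small exceptional set, and not only a bound on average.

Fix an even Schwartz function $\varphi$ on $\R$ such that $\widehat\varphi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $h=2\varphi(2\,\cdot)-\varphi$, so that $\widehat h$ is supported in $\{1\leq|t|\leq4\}$.

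\begin{lem}\label{lem:piece} Let $f$ be $K$-admissible. Let $A$ be a power of $2$, and let $S,B$ be real numbers such that $\min(A,S,B,AB/S)\geq2^{N/2}$. Put
\[ \Delta(a)=\sup_{s_0,J}\Big|\frac1{S|J|}\sum_{s\in\Z}\sum_{b\in J}h\Big(\frac{s-s_0}S\Big)f(a,s,b)\Big|,\]
where $s_0\in\Z$ and $J$ is an interval of length at least $B$. Then $\Delta(a)\leq CKN^{-\kappa/3}$ for all $a\in[A]$ outside a set of proportion at most $2^{-\sqrt N}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flat} assuming Lemma~\ref{lem:piece}]
For each class $\cC=(s_*,b_*)+q\Z^2$ with $q\leq Q$, apply Lemma~\ref{lem:piece} to $f'(a,s,b)=f(a,s_*+qs,b_*+qb)$, with $B/(2qM)$ in place of $B$, and with each of the scales
\[ \frac{2^iS}{qM^2},\qquad1\leq i\leq3\log_2M,\]
in place of $S$. The union of the exceptional sets has proportion at most $3Q^3(\log_2M)2^{-\sqrt N}\leq2^{-N^{1/3}}$. Fix $a$ outside of it.

In the new coordinates, $\cC\cap(I\times J)$ and $\cC\cap(I'\times J)$ are boxes $I_1\times J_1$ and $I_1'\times J_1$. Here $|J_1|\geq B/(2qM)$, the intervals $I_1,I_1'$ have length at least $S/(2qM)$, and their union has diameter at most $2S/q$. Let $\Phi(s)$ be the mean of $f'(a,s,\cdot)$ on $J_1$. Put $\varphi_T(s)=\varphi(s/T)/T$, which has sum $1$ on $\Z$ for $T>2$ by the Poisson formula. With $T_-=S/(qM^2)$ and $T_+=SM/q$, telescoping gives
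\[ \|\Phi*\varphi_{T_-}-\Phi*\varphi_{T_+}\|_\infty\leq C(\log M)KN^{-\kappa/3}.\]
The means of $\Phi$ and of $\Phi*\varphi_{T_-}$ on $I_1$ differ by $O(T_-/|I_1|)=O(1/M)$, and likewise on $I_1'$. The function $\Phi*\varphi_{T_+}$ is $O(1/T_+)$-Lipschitz, so it varies by $O(1/M)$ on $I_1\cup I_1'$. The difference to be estimated is thus
\[O\big((\log N)^4N^{\alpha-\kappa/3}+1/M\big),\]
which is less than $\varepsilon$ because $2\alpha<\kappa/3$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:piece}}

Let $\tau=C_1KN^{-\kappa/3}$, where $C_1$ is a large constant. Suppose that $E=\{a\in[A]\mid\Delta(a)>\tau\}$ has proportion larger than $2^{-\sqrt N}$. Put $L=\lfloor N^{1/3}\rfloor$.

We first find in $E$ half of the directions of a Besicovitch set. The numbers
\[A_-=\max(1,4^LS/B),\qquad A_+=4^{-L}\min(A,S)\]
satisfy $A_+/A_-\geq2^{N/2-4L}$. So $[A_-,A_+]$ contains powers of two $A_i=2^{iL}A_0$ for $0\leq i\leq\lceil\sqrt N\rceil$. Suppose that for every $i<\lceil\sqrt N\rceil$, in every dyadic interval of length $A_{i+1}$, at most half of the $2^L$ dyadic subintervals of length $A_i$ meet $E$. Then $E$ would have proportion at most $2^{-\sqrt N}$. Hence, after translating the variable $a$, there are $A'\in[A_-,A_+]$, a set $\cJ\subset[2^L]$ with $|\cJ|\geq2^{L-1}$, and elements
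\[ a_j\in E,\qquad j\leq a_j/A'<j+1\qquad(j\in\cJ).\]
Put $B'=S/A'$ and $V=SB'$. Then $4^L\leq B'\leq4^{-L}B$.

Next we smooth the average in $b$. Fix a real Schwartz function $\rho$ with $\int\rho^2=1$ and $\widehat\rho$ supported in $[-\frac1{10},\frac1{10}]$. By the Poisson formula, $b\mapsto\rho(b/B')^2/B'$ is a probability on $\Z$. Convolving with it changes the uniform probability on an interval of length at least $B$ by $O(4^{-L})$ in $\ell_1$. So for each $j\in\cJ$, after a translation of $(s,b)$ that depends on $j$ and is allowed by (ii) in \S\ref{subsec:square}, we have $|\Theta_j(h)|\geq\tau/2$, where
\[ \Theta_j(h)=\frac1V\sum_{s,b\in\Z}h(s/S)\,\rho(b/B')^2f(a_j,s,b).\]
We can write $h=h_1+\overline{h_2}$, where $h_1,h_2$ are Schwartz functions with Fourier transforms supported in $[1,4]$. Since $f$ is real, we reach a contradiction for $C_1$ large if we prove that for $h_*\in\{h_1,h_2\}$,
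\begin{equation}\label{eq:goal} \sum_{j\in\cJ}|\Theta_j(h_*)|\leq CK2^LL^{-\kappa}.\end{equation}

For $z\in\R$, let
\[ u_z(x)=h_*(x)\rho(x-z)e(3x/4),\qquad v_z(x)=\rho(x-z)e(3x/4).\]
Then $h_*=\int u_z\overline{v_z}\,dz$. The function $\widehat{u_z}$ is supported in $[0.15,3.35]$ and bounded by $m(z)=\|h_*\rho(\cdot-z)\|_1$, where $\int m(z)\,dz\leq C$. The function $\widehat{v_z}$ is supported in $[-1,-\frac12]$ and bounded by $C$. With $y_j$ as in Lemma~\ref{lem:lines}, define
\[ g_j(\eta,\xi)=\sum_{s,b}u_z(s/S)\rho(b/B')\,e\big(s\eta+b(\xi+y_j/B')\big),\]
and define $g_j'$ in the same way with $v_z$ in place of $u_z$. By Parseval's identity,
\begin{equation}\label{eq:parseval} \langle T_{a_j}g_j,g_j'\rangle=V\,\Theta_j(u_z\overline{v_z}).\end{equation}

Use the coordinates $t=S\eta$ and $y=-B'\xi$ near the origin of $\T^2$, so that $d\eta\,d\xi=dt\,dy/V$. By the Poisson formula,
\[ \sigma_{a_j}g_j=V\,\widehat{u_z}(t)\,\widehat\rho\Big(\frac{a_j}{A'}t+y_j-y\Big),\]
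and similarly for $g_j'$. There is no wrapping around the torus, because $S,B'\geq4^L$ while $t=O(1)$ and $y=O(2^L)$ on the supports. Both functions are supported in the tube $|y-\ell_j(t)|\leq4$.

By the first part of Lemma~\ref{lem:lines}, the supports of the $\sigma_{a_j}g_j$ have bounded overlap. Therefore
\[ \Big\|\big(\sum_j|\sigma_{a_j}g_j|^2\big)^{\frac12}\Big\|_p\leq Cm(z)V\Big(\frac{2^L}V\Big)^{\frac1p}.\]
The square function of the $\sigma_{a_j}g'_j$ has $L_2$ norm at most $CV(2^L/V)^{1/2}$. By the second part of Lemma~\ref{lem:lines}, it is supported in a set of measure at most $C2^L/(LV)$. H\"older's inequality gives
\[ \Big\|\big(\sum_j|\sigma_{a_j}g'_j|^2\big)^{\frac12}\Big\|_r\leq CV\Big(\frac{2^L}V\Big)^{\frac1r}L^{-\kappa}.\]
The shears are unitary on $L_2(\T^2)$. So the Cauchy-Schwarz and H\"older inequalities, followed by \eqref{eq:A2}, yield
\[ \sum_{j\in\cJ}|\langle T_{a_j}g_j,g_j'\rangle|\leq\sum_{j\in\cJ}\int|\sigma_{a_j}T_{a_j}g_j|\,|\sigma_{a_j}g_j'|\leq CKm(z)V2^LL^{-\kappa}.\]
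Using \eqref{eq:parseval} and integrating in $z$, we obtain \eqref{eq:goal}. \qed

\section{Arithmetic structure of idempotent symbols}\label{sec:arithmetic}

\subsection{Proof of Lemma~\ref{lem:rational}}

The inequalities \eqref{eq:A1} and \eqref{eq:A2} say that the spectrum of $f(a,\cdot,\cdot)$ concentrates on a small set independent of $a$, both before and after the shear $\sigma_a$. We show that this is only possible near rational values of $\eta$.

Put $A'=\min(A,S/M)$ and $B'=S/A'$. These are powers of $2$ with $M\leq A'\leq A$ and $M\leq B'\leq B$. Cutting $[A]\times[B]$ into translates of $[A']\times[B']$, we may assume that $AB=S$ and $A,B\geq M$. Let $V=SB$.

Fix $w\in C_c^\infty(\R)$ with $0\leq w\leq1$ and $w=1$ on $[0,1]$, and let
\[ D(\eta,\xi)=\sum_{s,b}w(s/S)w(b/B)e(s\eta+b\xi),\qquad G_a=T_aD.\]
We have $|D|\leq CV(1+S\|\eta\|)^{-4}(1+B\|\xi\|)^{-2}$. For $a\in[A]$ we also have $B\|a\eta\|\leq S\|\eta\|$, and hence
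\[ |\sigma_aD|\leq CV(1+S\|\eta\|)^{-2}(1+B\|\xi\|)^{-2}.\]
Let $u_1=(\E_a|G_a|^2)^{1/2}$ and $u_2=(\E_a|\sigma_aG_a|^2)^{1/2}$, where $\E_a$ is the mean over $[A]$. By \eqref{eq:A1} and \eqref{eq:A2} for the exponent $r$, and since $K\leq1/\delta$,
\[ \|u_i\|_r^r\leq CK^rV^{r-1}\leq C\delta^{-2}V^{r-1}\qquad(i=1,2).\]
Put $t=\delta^{5/(2-r)}$ and $\Omega_i=\{u_i>tV\}$. Then
\begin{equation}\label{eq:levelsets} \int_{\T^2\setminus\Omega_i}u_i^2\leq C\delta^3V,\qquad|\Omega_1|\leq C\delta^{-2}t^{-2}V^{-1}.\end{equation}

For fixed $\eta$, the function $u_2(\eta,\cdot)$ is $CBV$-Lipschitz, and by Parseval's identity $\int u_2(\eta,\xi)^2d\xi\leq CV^2/B$. Each point of the section $\{\xi\mid(\eta,\xi)\in\Omega_2\}$ is the center of an arc of length $t/(CB)$ on which $u_2>tV/2$. So a $\frac1{2B}$-separated subset of this section has at most $Ct^{-3}$ points, and the section is covered by $Ct^{-3}$ arcs of length $1/B$.

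Put $\beta=\delta^5t^5$. Let $\mathfrak m$ be the set of $\eta\in\T$ such that no arc of length $1/B$ contains $a\eta$ for more than $\beta A$ values of $a\in[A]$. For $\eta\in\mathfrak m$ and any $\xi$, the proportion of $a\in[A]$ with $(\eta,\xi-a\eta)\in\Omega_2$ is at most $Ct^{-3}\beta$. We split the following integral according to whether $(\eta,\xi)\notin\Omega_1$, or $(\eta,\xi-a\eta)\notin\Omega_2$, or neither. By \eqref{eq:levelsets} and the bound $|G_a|\leq CV$,
\begin{equation}\label{eq:minor} \E_a\int_{\mathfrak m\times\T}|G_a|^2\leq C\delta^3V+CV^2|\Omega_1|\,t^{-3}\beta\leq C\delta^3V.\end{equation}

We now recall the standard argument from the circle method showing that every $\eta\notin\mathfrak m$ is close to a rational. Some arc of length $1/B$ contains $a\eta$ for more than $\beta A$ values of $a$. Two of these values differ by some $1\leq q\leq2/\beta$, so $\theta=\|q\eta\|\leq1/B$. Suppose that $\theta>0$, and cut $[A]$ into $q$ progressions of step $q$. Along each of them, $a\eta$ moves by steps of size $\theta$. It passes through the arc at most $2A\theta/q+2$ times, with at most $2/(B\theta)$ points at each passage. Hence
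\[ \beta A\leq\frac{4A}B+\frac{4q}{B\theta}.\]
Since $B\geq M\geq8/\beta$, we get $\theta\leq8q/(\beta S)$. So in all cases $\eta$ is within $8/(\beta S)$ of a rational with denominator at most $2/\beta\leq M$.

Splitting its Fourier transform accordingly, we can write
\[ w(s/S)f(a,s,b)=R_{a,b}(s)+\sum_\omega e(\omega s)\,v_{\omega,a,b}(s).\]
Here $R_{a,b}$ is the part carried by $\mathfrak m$, and the sum runs over at most $4\beta^{-2}$ elements $\omega\in\cR$. Each $v=v_{\omega,a,b}$ has spectrum within $8/(\beta S)$ of $0$ and satisfies $\|v\|_{\ell_2}\leq CS^{1/2}$. By the Cauchy-Schwarz inequality, $|v(s+1)-v(s)|\leq C\beta^{-3/2}/S$. So on each interval $I$ of length $S/M$, the sum over $\omega$ is uniformly within $C\beta^{-7/2}/M$ of an element of $\cV$. By \eqref{eq:minor} and Parseval's identity, the mean of $\|R_{a,b}\|_{\ell_2}^2$ over $[A]\times[B]$ is at most $C\delta^3S$. The mean in the lemma is therefore at most $C\delta^3+C\beta^{-7}M^{-2}\leq\delta^2$. \qed

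\subsection{Proof of Lemma~\ref{lem:zeroone}}

The elements of $\cV$ can have a period as large as the least common multiple of $1,\dots,M$, which is far beyond $Q$. We first show that at moderate accuracy, a much smaller period is enough.

\begin{lem}\label{lem:periodic} There is a constant $C_2\geq1$ such that the following holds, with $\gamma=\varepsilon/(200C_2)$. Let $\phi$ be as in Lemma~\ref{lem:zeroone}. Let $\cB$ be a box with sides at least $2^{N/2}$, and $\cC$ a class of modulus $q\leq Q$. Assume that $\langle|\phi-\psi|^2\rangle_{\cC,\cB}\leq\gamma$ for some $\psi\in\cV\otimes\cV$. Then there are an integer $q'\leq M^{CN^{1/5}}$ and a function $\chi:\cC\to\{0,1\}$, constant on the subclasses of modulus $qq'$, such that
\[ \langle|\phi-\chi|\rangle_{\cC,\cB}\leq C_2\gamma.\]
\end{lem}

\begin{proof}
Write $\cC\cap\cB=x_0+q\cB'$, where $\cB'$ is a box with sides at least $2^{N/3}$, and let $\phi'(x)=\phi(x_0+qx)$. As in (ii) of \S\ref{subsec:square}, $\phi'$ is a multiplier of norm at most $K$ on $L_r(\T^2)$. The function $\psi(x_0+q\,\cdot)$ still belongs to $\cV\otimes\cV$, so $\dist_{\cB'}(\phi',\cV\otimes\cV)^2\leq2\gamma$. For $\omega\in\cR^2$, let $e_\omega(x)=e(\omega\cdot x)$, and let $c_\omega$ be the mean of $\phi'\overline{e_\omega}$ on $\cB'$.

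If $G$ is a trigonometric polynomial on $\T$ with spectrum in an interval of length $n$, and $X\subset\T$ is $\frac1n$-separated, then $\sum_{\omega\in X}|G(\omega)|^r\leq Cn\|G\|_r^r$. This classical inequality follows by bounding $|G(\omega)|^r$ by the integral of $n|G|^r+r|G|^{r-1}|G'|$ over the arc of length $\frac1n$ centered at $\omega$, and applying Bernstein's inequality after a modulation. The set $\cR$ is $M^{-2}$-separated, so we can apply it in each variable to
\[G(\theta)=\sum_{x\in\cB'}\phi'(x)e(x\cdot\theta).\]
This polynomial is the image of the Dirichlet kernel of $\cB'$ under the multiplier, so $\|G\|_r^r\leq CK^r|\cB'|^{r-1}$. We obtain
\[ \sum_{\omega\in\cR^2}|c_\omega|^r\leq C_3K^r\]
for some constant $C_3$. Define $\beta$ by $C_3K^r\beta^{2-r}=\gamma$, and let $\Sigma=\{\omega\in\cR^2\mid|c_\omega|>\beta\}$. Then $\sum_{\omega\notin\Sigma}|c_\omega|^2\leq\gamma$. Since $2-r\geq2\kappa$, we also have
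\[ |\Sigma|\leq\gamma\beta^{-2}\leq CN^{6\alpha/(2-r)}\leq CN^{1/5}.\]

The Gram matrix of $(e_\omega)_{\omega\in\cR^2}$ in $L_2(\cB')$ has size at most $M^4$ and off-diagonal entries at most $M^22^{-N/3}$. It is thus within $2^{-N/4}$ of the identity in operator norm. It follows that the orthogonal projection of $\phi'$ onto $\cV\otimes\cV$ is within $O(2^{-N/4})$ of $\sum_\omega c_\omega e_\omega$. Consequently $\psi'=\sum_{\omega\in\Sigma}c_\omega e_\omega$ satisfies $\dist_{\cB'}(\phi',\psi')^2\leq10\gamma$.

The function $\psi'$ is $q'\Z^2$-periodic, where $q'\leq M^{2|\Sigma|}$ is the product of the denominators occurring in $\Sigma$. Put $\chi(x_0+qx)=1$ if $\operatorname{Re}\psi'(x)>\frac12$, and $\chi(x_0+qx)=0$ otherwise. Since $\phi'$ takes values in $\{0,1\}$, we have $|\phi'(x)-\chi(x_0+qx)|\leq4|\phi'(x)-\psi'(x)|^2$. The lemma follows with $C_2=50$.
\end{proof}

We can now prove Lemma~\ref{lem:zeroone}. Choose $\psi_n\in\cV\otimes\cV$ as in (a). For a class $\cC$, put
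\[ m_n(\cC)=\langle\phi\rangle_{\cC,\cB_n},\qquad\mathcal E(\cC)=\sum_{n=0}^\ell\langle|\phi-\psi_n|^2\rangle_{\cC,\cB_n}.\]
Suppose that $|m_0(\Z^2)-m_\ell(\Z^2)|\geq\varepsilon$. We construct classes $\cC_j$ of modulus $q_j$ and indices $n_j<n_j'$ such that
\begin{equation}\label{eq:induction}
|m_{n_j}(\cC_j)-m_{n_j'}(\cC_j)|\geq\varepsilon,\qquad\mathcal E(\cC_j)\leq11N\delta\Big(\frac2\varepsilon\Big)^j,\qquad q_j\leq M^{CjN^{1/5}},
\end{equation}
and $n'_{j+1}-n_{j+1}\leq\lceil(n_j'-n_j)/2\rceil$. We start from $\cC_0=\Z^2$ and $(n_0,n_0')=(0,\ell)$, and we stop when $n_j'=n_j+1$. This takes $O(\log N)$ steps. For such $j$, the last two bounds in \eqref{eq:induction} imply that $\mathcal E(\cC_j)\leq\gamma$ and $q_j\leq Q$. So the final class contradicts (b), and it only remains to describe one step.

Write $\cC,q,n,n'$ for $\cC_j,q_j,n_j,n_j'$, and assume that $n'\geq n+2$. Apply Lemma~\ref{lem:periodic} to $\cB_n$ and to $\cB_{n'}$, and let $q'$ be the product of the two integers that it provides. We get functions $\chi,\chi'$ with values in $\{0,1\}$, constant on the subclasses of $\cC$ of modulus $qq'$, and $qq'\leq Q$. Let $\cC'$ be a uniformly random such subclass. Then
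\[ \E|m_n(\cC')-\chi(\cC')|\leq C_2\gamma+O(2^{-N/3})\leq\frac\varepsilon{100},\]
and the same holds for $m_{n'}$ and $\chi'$. Since $\E m_n(\cC')=m_n(\cC)$ and $\E m_{n'}(\cC')=m_{n'}(\cC)$, the probability that $\chi(\cC')\neq\chi'(\cC')$ is at least $0.98\,\varepsilon$. On the other hand $\E\,\mathcal E(\cC')=\mathcal E(\cC)$. By Markov's inequality, the three events
\[ |m_n(\cC')-\chi(\cC')|>\tfrac14,\qquad|m_{n'}(\cC')-\chi'(\cC')|>\tfrac14,\qquad\mathcal E(\cC')>\tfrac2\varepsilon\,\mathcal E(\cC)\]
have total probability at most $\frac\varepsilon{25}+\frac\varepsilon{25}+\frac\varepsilon2<0.98\,\varepsilon$. So there is a subclass $\cC_{j+1}$ with
\[ |m_n(\cC_{j+1})-m_{n'}(\cC_{j+1})|\geq\tfrac12,\qquad\mathcal E(\cC_{j+1})\leq\tfrac2\varepsilon\,\mathcal E(\cC).\]
Cut $[n,n']$ at $\lfloor(n+n')/2\rfloor$. Between the endpoints of one of the two halves, the mean of $\phi$ on $\cC_{j+1}$ changes by at least $\frac14\geq\varepsilon$. We take these endpoints as $n_{j+1}$ and $n'_{j+1}$. This completes the induction, and with it the proof of Theorem~\ref{thm:regularity}. \qed

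\begin{thebibliography}{10}

\bibitem{BF}
M.~Bo\.zejko and G.~Fendler.
\newblock A note on certain partial sum operators.
\newblock In {\em Quantum probability}, Banach Center Publ. 73, pages 117--125, 2006.

\bibitem{dlS}
M.~de~la Salle.
\newblock Kakeya conjecture and high-rank lattice von {N}eumann algebras.
\newblock arXiv:2602.14623, 2026.

\bibitem{dLdlS1}
T.~de~Laat and M.~de~la Salle.
\newblock Approximation properties for noncommutative {$L^p$}-spaces of high rank lattices and nonembeddability of expanders.
\newblock {\em J. Reine Angew. Math.}, 737:49--69, 2018.

\bibitem{dLdlS2}
T.~de~Laat and M.~de~la Salle.
\newblock Actions of higher rank groups on uniformly convex {B}anach spaces.
\newblock arXiv:2303.01405, 2023.

\bibitem{Fef}
C.~Fefferman.
\newblock The multiplier problem for the ball.
\newblock {\em Ann. of Math. (2)}, 94:330--336, 1971.

\bibitem{JR}
M.~Junge and Z.-J. Ruan.
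\newblock Approximation properties for noncommutative {$L_p$}-spaces associated with discrete groups.
\newblock {\em Duke Math. J.}, 117(2):313--341, 2003.

\bibitem{Kei}
U.~Keich.
\newblock On {$L^p$} bounds for {K}akeya maximal functions and the {M}inkowski dimension in {$\mathbb R^2$}.
\newblock {\em Bull. London Math. Soc.}, 31(2):213--221, 1999.

\bibitem{Laf}
V.~Lafforgue.
\newblock Un renforcement de la propri\'et\'e ({T}).
\newblock {\em Duke Math. J.}, 143(3):559--602, 2008.

\bibitem{LdlS}
V.~Lafforgue and M.~de~la Salle.
\newblock Noncommutative {$L^p$}-spaces without the completely bounded approximation property.
\newblock {\em Duke Math. J.}, 160(1):71--116, 2011.

\bibitem{LL}
X.~Lai and S.~Liu.
\newblock Sharp exponents for completely bounded {S}chur approximation on {$\SL_3$} groups.
\newblock arXiv:2612.13184, 2026.

\bibitem{LO}
V.~Lebedev and A.~Olevskii.
\newblock Idempotents of {F}ourier multiplier algebra.
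\newblock {\em Geom. Funct. Anal.}, 4(5):539--544, 1994.

\bibitem{LMR}
A.~Lubotzky, S.~Mozes, and M.~S. Raghunathan.
\newblock The word and {R}iemannian metrics on lattices of semisimple groups.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 91:5--53, 2000.

\bibitem{LP}
F.~Lust-Piquard.
\newblock In\'egalit\'es de {K}hintchine dans {$C_p$} {$(1<p<\infty)$}.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 303(7):289--292, 1986.

\bibitem{MV}
T.~Mei and S.~Vargas-Loaiza.
\newblock Fourier rearrangements on discrete groups: {$L^p$} and operator-norm subsequence convergence.
\newblock arXiv:2609.15823, 2026.

\bibitem{NR}
S.~Neuwirth and \'E.~Ricard.
\newblock Transfer of {F}ourier multipliers into {S}chur multipliers and sumsets in a discrete group.
\newblock {\em Canad. J. Math.}, 63(5):1161--1187, 2011.

\bibitem{Opp}
I.~Oppenheim.
\newblock Banach property ({T}) for {$\SL_n(\mathbb Z)$} and its applications.
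\newblock {\em Invent. Math.}, 234:893--930, 2023.

\bibitem{OST}
B.~Ozbekbay, F.~Sukochev, and K.~Tulenov.
\newblock Trigonometric bases in noncommutative {$L_p(\mathbb T^d_\theta)$} spaces and associated partial sum operators.
\newblock arXiv:2606.19360, 2026.

\bibitem{PST}
J.~Parcet, M.~de~la Salle, and E.~Tablate.
\newblock The local geometry of idempotent {S}chur multipliers.
\newblock {\em Forum Math. Pi}, 13:Paper No. e14, 2025.

\bibitem{PX}
G.~Pisier and Q.~Xu.
\newblock Non-commutative {$L^p$}-spaces.
\newblock In {\em Handbook of the geometry of {B}anach spaces, {V}ol. 2}, pages 1459--1517. North-Holland, Amsterdam, 2003.

\end{thebibliography}

\end{document}
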